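\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathsf I}
\newcommand{\sL}{\mathsf L}
\newcommand{\sH}{\mathsf H}
\newcommand{\hpsi}{\widehat\psi}
\newcommand{\vr}{\varrho}
\newcommand{\zz}{\mathfrak z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Compressible dilute polymers with the Kramers stress]
{Global solutions to three-dimensional compressible bead-spring chain models with the classical Kramers stress for $\gamma>9/8$}
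\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global solutions to the compressible Navier--Stokes--Fokker--Planck system for dilute solutions of FENE-type bead-spring chains with centre-of-mass diffusion, in a bounded three-dimensional domain. The pressure is $c_p\rho^\gamma$ with any $\gamma>\frac98$, the data are only required to have finite energy, and the extra stress may be the classical Kramers expression. The existence theorem of Barrett and S\"uli requires $\gamma>\frac32$ and an additional stress $-\zz\vr^2\Id$, $\zz>0$, where $\vr$ is the polymer number density. For $\zz>0$ our solutions are weak solutions in the usual sense. For $\zz=0$ the Fokker--Planck equation holds in renormalized form. The main step is a bound on the momentum, proved by induction on scales, for flows whose stress is not square-integrable.
\end{abstract}

\maketitle

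\section{Introduction}\label{sec:1}

We prove a large-data existence theorem for a kinetic model of polymer chains suspended in a compressible viscous solvent. The model is that of Barrett and S\"uli \cite{BS}. The solvent fills a bounded domain $\Omega\subset\R^3$. Given $T>0$, its density $\rho$ and velocity $u$ satisfy, in $\Omega_T:=\Omega\times(0,T)$,
\begin{subequations}\label{NS}
\begin{align}
\partial_t\rho+\dv(\rho u)&=0,\label{mass}\\
\partial_t(\rho u)+\dv(\rho u\otimes u)-\dv S(u)+\nabla p(\rho)&=\rho f+\dv\tau(\psi),\label{mom}
\end{align}
\end{subequations}
with $u=0$ on $\partial\Omega$ and $(\rho,\rho u)=(\rho_0,\rho_0u_0)$ at $t=0$. Operators without a subscript act in $x$. The pressure and the viscous stress are
\[
p(\rho)=c_p\rho^\gamma,\qquad
S(u)=\mu^S\big[\tfrac12(\nabla u+\nabla u^{\rm T})-\tfrac13(\dv u)\Id\big]+\mu^B(\dv u)\Id,
\]
with constants $c_p,\mu^S>0$ and $\mu^B\ge0$.

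A chain consists of $K$ springs. Its conformation $q=(q_1,\dots,q_K)$ ranges over $D=D_1\times\dots\times D_K$, where $D_i\subset\R^3$ is the open ball of radius $\sqrt{b_i}$ about the origin and $b_i>2$. The $i$th spring has a nonnegative potential $U_i\in C^1[0,b_i/2)$ with $U_i(0)=0$. Let $M_i$ be the probability density on $D_i$ proportional to $\exp(-U_i(\frac12|q_i|^2))$, and let $M=\prod_iM_i$. As in \cite{BS}, we assume that, up to positive constant factors,
\begin{equation}\label{springs}
M_i(q_i)\asymp\operatorname{dist}(q_i,\partial D_i)^{\theta_i},\qquad
U_i'(\tfrac12|q_i|^2)\asymp\operatorname{dist}(q_i,\partial D_i)^{-1},\qquad\theta_i>1.
\end{equation}
The FENE potential is an example. The density $\psi=M\hpsi$ of the chains solves
\begin{equation}\label{FP}
\partial_t\psi+\dv(u\psi)+\sum_{i=1}^K\dv_{q_i}J_i=\varepsilon\Delta\psi,\qquad
J_i:=(\nabla u)q_i\,\psi-\frac1{4\lambda}\sum_{j=1}^KA_{ij}M\nabla_{q_j}\hpsi,
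\end{equation}
with $J_i\cdot q_i=0$ for $q_i\in\partial D_i$, vanishing normal derivative on $\partial\Omega$, and $\psi=\psi_0$ at $t=0$. Here $\varepsilon,\lambda>0$, and $(A_{ij})$ is symmetric with smallest eigenvalue $a_0>0$. The polymer number density $\vr:=\int_D\psi\dd q$ then solves
\begin{equation}\label{number}
\partial_t\vr+\dv(u\vr)=\varepsilon\Delta\vr
\end{equation}
with a homogeneous Neumann condition. The extra stress is
\begin{equation}\label{tau}
\tau(\psi)=k\Big[\sum_{i=1}^K\int_D\psi\,U_i'\,q_i\otimes q_i\dd q-(K+1)\vr\,\Id\Big]-\zz\vr^2\Id,\qquad k>0,\quad\zz\ge0.
\end{equation}
For $\zz=0$ this is the classical Kramers expression.

\begin{definition}
We refer to \eqref{NS}--\eqref{tau}, with the stated initial and boundary conditions, as problem {\rm(P)}.
\end{definition}

Barrett and S\"uli \cite[Theorem 6.1]{BS} constructed global weak solutions to (P) when $\gamma>\frac32$, $\zz>0$, and $\rho_0$ and $\vr_0:=\int_D\psi_0\dd q$ are bounded. Their compactness argument needs the quadratic term in \eqref{tau}, and they suggest that the Kramers expression may require such a correction in a compressible solvent. In two dimensions they later reached $\zz=0$ and $\gamma>1$ \cite{BS2}. A quadratic term is also used by Bae and Trivisa \cite{BT} for rod-like molecules, and Feireisl, Lu and S\"uli \cite{FLS} study sequential stability for viscosities that depend on $\vr$. We know of no three-dimensional large-data existence result for (P) with $\zz=0$, or with $\gamma\le\frac32$.

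For a Newtonian fluid, the condition $\gamma>\frac32$ comes from the theory of Lions \cite{Lions} and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}. Two recent preprints go below it. Hong, Peng and Zhu \cite{HPZ} reach $\gamma>\frac43$ on the torus, and state that their result extends to bounded domains. They regularize the optimal transport test functions of Serre's compensated integrability \cite{Serre}. Liu and Zhang \cite{LZ} reach $\gamma>\frac98$ on $\R^3$ by bounding $\rho u$ in $L^2_tH^{-1+\alpha}_x$ for
\begin{equation}\label{LZrange}
0<2\alpha<\min\Big\{\frac16,\ \frac{8\gamma-9}{4\gamma+1}\Big\}.
\end{equation}
The threshold $\frac98$, the second exponent in \eqref{LZrange}, and the idea of deducing compactness from such a bound are due to them. Both papers treat a stress in $L^2(\Omega_T)$. The polymeric stress is not known to lie in that space, even when $\zz>0$.

Our main result, Theorem \ref{main}, states that \emph{problem {\rm(P)} has a global bounded-energy solution for every $\gamma>\frac98$, every $\zz\ge0$, and all data of finite energy}. The momentum equation holds in the sense of distributions, with no defect measure. The Fokker--Planck equation holds in a renormalized sense, and in the usual weak sense if $\zz>0$. With $\psi_0=0$ the theorem also lowers the Newtonian threshold in bounded domains from $\frac43$ to $\frac98$. We do not settle the range $1<\gamma\le\frac98$.

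The starting point is the energy balance. Let $\mathcal F(s)=s(\log s-1)+1$ and
\[
\mathcal E(t):=\int_\Omega\Big[\tfrac12\rho|u|^2+\frac{c_p\rho^\gamma}{\gamma-1}+\zz\vr^2+k\int_DM\mathcal F(\hpsi)\dd q\Big]\dd x .
\]
Smooth solutions satisfy (see \cite[Section 1]{BS})
\begin{multline*}
\mathcal E'+\int_\Omega\big[S(u):\nabla u+2\varepsilon\zz|\nabla\vr|^2\big]\dd x\\
+k\int_{\Omega\times D}M\Big[4\varepsilon\big|\nabla\sqrt{\hpsi}\big|^2+\frac1\lambda\sum_{i,j}A_{ij}\nabla_{q_i}\sqrt{\hpsi}\cdot\nabla_{q_j}\sqrt{\hpsi}\Big]\dd q\dd x=\int_\Omega\rho f\cdot u\dd x .
\end{multline*}
This leaves two difficulties. For $\zz=0$ it gives only $\vr\in L^{5/3}(\Omega_T)$, so the drag term $(\nabla u)q_i\psi$ need not be integrable. For $\gamma\le\frac32$ it does not prevent concentration of $\rho|u|^2$: a lump of radius $r$, mass $r$ and speed $r^{-1/2}$ has bounded energy and dissipation as $r\to0$. The proof has five steps.

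\emph{Step 1.} In Section \ref{sec:2} we approximate (P) by problems solved in \cite{BS}, and derive an equation for $H(\vr)\psi$, where $H$ is a cut-off function.

\emph{Step 2.} In Section \ref{sec:3} a De Giorgi-type iteration shows that, on time intervals of moderate dissipation, $\vr$ is bounded apart from a very small mass.

\emph{Step 3.} In Section \ref{sec:4} we bound the momentum. We apply Serre's idea one scale at a time, on space-time cells whose shapes are chosen by entropic optimal transport. Step 2 controls the polymeric stress on these cells. The argument does not use the estimates of \cite{HPZ,LZ}. It gives a bound on $\rho|u|$ rather than $\rho u$, without the restriction $2\alpha<\frac16$ in \eqref{LZrange}.

\emph{Step 4.} In Section \ref{sec:5} we pass to the limit in the Fokker--Planck equation. We use renormalization \cite{DL} and strong convergence of truncations, as in the theory of parabolic equations with $L^1$ data \cite{BM}.

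\emph{Step 5.} In Section \ref{sec:6} we prove the effective viscous flux identity scale by scale, and conclude by the Lions--Feireisl method.

\section{The polymer models $({\rm P})$ and $({\rm P}_n)$}\label{sec:2}

Throughout we assume \eqref{springs} and
\begin{equation}\label{data}
\begin{gathered}
\partial\Omega\in C^{2,\theta},\ \theta\in(0,1);\qquad\gamma>\tfrac98;\qquad\zz\ge0;\qquad f\in L^2(0,T;L^\infty(\Omega));\\
\rho_0\ge0,\qquad\psi_0\ge0,\qquad\mathcal E_0<\infty,
\end{gathered}
\end{equation}
where $\mathcal E_0$ is the energy of the measurable data $(\rho_0,u_0,\psi_0)$. We write $H^1_M$ for the Sobolev space on $\Omega\times D$ with weight $M$. The constant $c_0>0$ is that of Korn's inequality, so that $\int_\Omega S(w):\nabla w\ge\mu^Sc_0\|w\|_{H^1}^2$ on $H^1_0(\Omega)$.

\begin{definition}\label{def}
A triple $(\rho,u,\psi)$ with $\rho,\psi\ge0$ is a \emph{bounded-energy renormalized solution} to {\rm(P)} if the following hold.

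{\rm(i)} $\rho\in C_w([0,T];L^\gamma(\Omega))$, $u\in L^2(0,T;H^1_0(\Omega))$, $\rho u\in C_w([0,T];L^{\frac{2\gamma}{\gamma+1}}(\Omega))$, $\hpsi^{1/2}\in L^2(0,T;H^1_M)$, and for a.e.\ $t$
\begin{multline}\label{energy}
\mathcal E(t)+\int_0^t\Big[\mu^Sc_0\|u\|_{H^1}^2+2\varepsilon\zz\|\nabla\vr\|_{L^2}^2
+k\int_{\Omega\times D}M\Big(\frac{a_0}{2\lambda}\big|\nabla_q\sqrt{\hpsi}\big|^2+2\varepsilon\big|\nabla\sqrt{\hpsi}\big|^2\Big)\Big]\dd t'\\
\le{\rm e}^t\Big[\mathcal E_0+\tfrac12\|\rho_0\|_{L^1}\int_0^t\|f\|_{L^\infty}^2\dd t'\Big].
\end{multline}

{\rm(ii)} With $\rho$ and $u$ extended by zero, the equation
\begin{equation}\label{renmass}
\partial_tb(\rho)+\dv(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dv u=0,\qquad b(\rho)|_{t=0}=b(\rho_0),
\end{equation}
holds weakly on $\R^3\times[0,T)$, for $b(s)=s$ and for each $b\in C^1[0,\infty)$ that is constant for large $s$.

{\rm(iii)} Equations \eqref{mom} and \eqref{number} hold weakly, with their initial data, for test functions in $C_c^\infty(\Omega\times[0,T))$ and $C_c^\infty(\overline\Omega\times[0,T))$ respectively.

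{\rm(iv)} For all $H\in C_c^\infty[0,\infty)$ and $\varphi\in C_c^\infty(\overline{\Omega\times D}\times[0,T))$, with $H,H',H''$ evaluated at $\vr$,
\begin{multline}\label{renFP}
\int_{\Omega_T\times D}\Big[H\psi\,(\partial_t\varphi+u\cdot\nabla\varphi)-\varepsilon\nabla(H\psi)\cdot\nabla\varphi+H\sum_iJ_i\cdot\nabla_{q_i}\varphi\Big]
+\int_{\Omega\times D}H(\vr_0)\psi_0\,\varphi|_{t=0}\\
=\int_{\Omega_T\times D}\Big[\vr H'\psi\dv u+2\varepsilon H'\nabla\vr\cdot\nabla\psi+\varepsilon H''|\nabla\vr|^2\psi\Big]\varphi .
\end{multline}
\end{definition}

The usual weak form of \eqref{FP} is \eqref{renFP} with $H\equiv1$. To compare the two, put
\[
\cG:=|\nabla u|^2+\rho|f|+\int_DM\Big(\big|\nabla\sqrt{\hpsi}\big|^2+\big|\nabla_q\sqrt{\hpsi}\big|^2\Big)\dd q,\qquad G(t):=1+\int_\Omega\cG\dd x .
\]
Integration by parts in $q$, as in \cite[Section 4.1]{BS}, gives
\begin{equation}\label{tau0}
\tau=\tau_0-(k\vr+\zz\vr^2)\Id,\qquad\tau_0:=k\sum_i\int_DM\,\nabla_{q_i}\hpsi\otimes q_i\dd q .
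\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|\nabla\sqrt\vr|^2\le\cG,\qquad|\tau_0|+|\nabla\vr|+\int_D\big(|\nabla\psi|+M|\nabla_q\hpsi|\big)\dd q\le C\sqrt{\vr\,\cG}.
\end{equation}
Hence every term in \eqref{renFP} is integrable. Also $\vr\in L^\infty(0,T;L^1)\cap L^1(0,T;L^3)$, so $u\vr\in L^1(\Omega_T)$.

\begin{lemma}\label{consistent}
If a bounded-energy renormalized solution satisfies $\vr|\nabla u|\in L^1(\Omega_T)$, then \eqref{renFP} holds with $H\equiv1$. This is the case whenever $\zz>0$.
\end{lemma}

\begin{proof}
Use $H(\cdot/N)$ in \eqref{renFP}, where $H=1$ on $[0,1]$. By \eqref{CS}, the terms containing derivatives of $H$ are bounded by
\[
C\int_{\{\vr\ge N\}}\big(\vr|\nabla u|+\cG+\sqrt{\vr\cG}\big),
\]
which tends to zero as $N\to\infty$. Dominated convergence applies to the other terms. If $\zz>0$, then \eqref{energy} gives $\vr\in L^2(\Omega_T)$.
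\end{proof}

Let $\Gamma=\max\{\gamma,8\}$. For $n\in\mathbb N$, problem $({\rm P}_n)$ is (P) with $p$, $\zz$ and the data replaced by
\begin{gather*}
p_n(s)=c_ps^\gamma+\kappa_n(s^4+s^\Gamma),\qquad\kappa_n=n^{-\Gamma-1},\qquad\zz_n=\zz+n^{-3},\\
\rho_{0,n}=\min\{\rho_0,n\},\qquad u_{0,n}=u_0\mathbf 1_{\{|u_0|\le n\}},\qquad\hpsi_{0,n}=\min\{\hpsi_0,n\}.
\end{gather*}
Its energy contains the additional density $\kappa_n(\rho^4/3+\rho^\Gamma/(\Gamma-1))$. By dominated convergence, the initial energies tend to $\mathcal E_0$, and $\rho_{0,n}$, $\rho_{0,n}u_{0,n}$, $\psi_{0,n}$ converge in $L^1$ to $\rho_0$, $\rho_0u_0$, $\psi_0$.

\begin{proposition}[{\cite[Theorem 5.1]{BS}}]\label{approx}
For each $n$ there is a triple $(\rho_n,u_n,\psi_n)$, with $\rho_n\in C_w([0,T];L^\Gamma(\Omega))$ and $\rho_n,\psi_n\ge0$, that satisfies {\rm(i)} and {\rm(iii)} of Definition \ref{def} for $({\rm P}_n)$. It also satisfies \eqref{renmass} with $b(s)=s$ and \eqref{renFP} with $H\equiv1$.
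\end{proposition}

The standing assumption $\gamma>\frac32$ of \cite{BS} is first used in Section 6 there, after this result. In Sections 3--5 of \cite{BS} the term $c_p\rho^\gamma$ enters only as a nonnegative increasing $C^1$ function, with a convex potential, that is dominated by the artificial pressure at large densities. The proposition therefore holds for all $\gamma>1$. Since $\Gamma\ge2$, the pair $(\rho_n,u_n)$ satisfies all of (ii) by the DiPerna--Lions theory \cite[Section 6.2]{NS}.

From here to the end of Section \ref{sec:4} we omit the index $n$ from the unknowns. The constants $C,c>0$ do not depend on $n$. The energy inequality and the Sobolev inequality give
\begin{gather}
\operatorname*{ess\,sup}_t\int_\Omega\Big[\rho|u|^2+p_n(\rho)+\vr+\zz_n\vr^2+\int_DM\mathcal F(\hpsi)\dd q\Big]\dd x+\int_0^TG\dd t\le C,\label{unif}\\
\|\vr(t)\|_{L^3(\Omega)}\le CG(t),\qquad
\|\vr\|_{L^{5/3}(\Omega_T)}+\|\sqrt{\zz_n}\,\vr\|_{L^{10/3}(\Omega_T)}+\|\tau\|_{L^{5/4}(\Omega_T)}\le C.\label{unif2}
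\end{gather}
The last bound uses \eqref{tau0} and \eqref{CS}.

\begin{lemma}\label{renapprox}
The solution of $({\rm P}_n)$ satisfies \eqref{renFP} for every $H\in C_c^\infty[0,\infty)$. Moreover $\vr\in C([0,T];L^1(\Omega))$, and for every $\beta\in C^2[0,\infty)$ with $\beta'$ and $\beta''$ bounded,
\begin{equation}\label{renvr}
\partial_t\beta(\vr)+\dv(u\beta(\vr))-\varepsilon\Delta\beta(\vr)=-(\vr\beta'(\vr)-\beta(\vr))\dv u-\varepsilon\beta''(\vr)|\nabla\vr|^2
\end{equation}
holds weakly, with test functions that need not vanish on $\partial\Omega$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $n$. Since $\zz_n>0$, we have $\vr\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$. Fix $\phi\in C^\infty(\overline D)$ and put $w=\int_D\psi\phi\dd q$. Then $|w|\le C\vr$ and $|\nabla w|^2\le C\vr\cG$. Thus $u\cdot\nabla w$, $w\dv u$ and $\int_DJ_i\cdot\nabla_{q_i}\phi\dd q$ lie in $L^1(\Omega_T)$. So $w$ solves a Neumann heat equation with integrable data, and $w\in C([0,T];L^1)$. The same holds for $\vr$, with right-hand side in $L^1(0,T;L^{3/2})$.

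Mollify both equations in time, and denote this by a superscript $\sigma$. At each time, elliptic regularity gives $\vr^\sigma\in W^{2,3/2}\subset W^{1,3}$. Also $|w^\sigma|\le C\vr^\sigma$ and $|\nabla w^\sigma|^2\le C\vr^\sigma\cG^\sigma$, so $\nabla w^\sigma\in L^{3/2}$. Let $\xi\in C_c^\infty(\overline\Omega\times(0,T))$. We may test the equation for $w^\sigma$ with $H(\vr^\sigma)\xi\in W^{1,3}\cap L^\infty$, and the equation for $\vr^\sigma$ with $H'(\vr^\sigma)w^\sigma\xi\in H^1\cap L^\infty$.

Add the two identities. Where $\vr^\sigma\in\operatorname{supp}H$, the function $w^\sigma$ is bounded and $|\nabla w^\sigma|^2+|\nabla\vr^\sigma|^2\le C\cG^\sigma$. As $\cG^\sigma\to\cG$ in $L^1$, we may let $\sigma\to0$. This gives \eqref{renFP} for $\varphi=\xi\phi$. Continuity in time supplies the initial term, and sums of such products are dense in $C^1$. Testing the equation for $\vr^\sigma$ with $\beta'(\vr^\sigma)\xi$ gives \eqref{renvr} in the same way.
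\end{proof}

\section{$n$-independent bounds on the polymer number density}\label{sec:3}

Fix $\delta\in(0,1)$ and $t_*\in(0,T)$. The constants in this section may depend on both.

\begin{lemma}\label{excess}
Let $I\subset[t_*,T)$ be an interval of length $\ell\le\min\{1,t_*/2\}$. Suppose that $\int_JG\le\Lambda|J|$ for all intervals $J$ with $I\subset J\subset(0,T)$. Then there is an $R\in[1,C\Lambda^2\ell^{-\delta}]$ such that
\begin{equation}\label{excess1}
\sup_{t\in I}\int_\Omega(\vr-R)_+\dd x\le CR(\Lambda\ell)^3 .
\end{equation}
\end{lemma}

\begin{proof}
Note that $\Lambda\ge1$. Let $a=4/\delta$, and define $\beta$ by $\beta(0)=\beta'(0)=0$ and $\beta''(s)=s^{a-2}(1+s)^{-a-1}$. Then $\beta(s)\asymp\min\{s^a,s\}$ and $s\beta'(s)-\beta(s)=a^{-1}(s/(1+s))^a$. Put
\[
Y_R(t)=\int_\Omega\beta(\vr/R)\dd x,\qquad v=\Big(\frac{\vr}{R+\vr}\Big)^{a/2}.
\]
We have $|\nabla v|^2\le C\beta''(\vr/R)|\nabla(\vr/R)|^2$, so \eqref{renvr} gives
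\[
Y_R'+c\|\nabla v\|_{L^2}^2\le CG^{1/2}\|v\|_{L^4}^2 .
\]
Since $0\le v\le1$ and $\int v^2\le CY_R$, we have $\|v\|_{L^4}^2\le C\|v\|_{L^6}Y_R^{1/3}$ and $\|v\|_{L^2}^2\le CY_R^{2/3}$. Hence $Y_R'+c\|v\|_{L^6}^2\le CGY_R^{2/3}$. Integrating, for $s<t$,
\begin{equation}\label{ode}
Y_R(t)+\int_s^t\|v\|_{L^6}^2\le C\Big(Y_R(s)^{1/3}+\int_s^tG\Big)^3 .
\end{equation}

Let $t_1=\sup I$. For $\ell\le\sigma\le t_*/2$, call the pair $(\sigma,R)$ \emph{admissible} if $Y_R(s)\le(\Lambda\sigma)^3$ for some $s\in[t_1-2\sigma,t_1-\sigma]$. By \eqref{ode}, an admissible pair satisfies
\begin{equation}\label{adm}
\sup_{[t_1-\sigma,t_1]}Y_R+\int_{t_1-\sigma}^{t_1}\|v\|_{L^6}^2\le C(\Lambda\sigma)^3 .
\end{equation}
There is always an $s\in[t_1-2\sigma,t_1-\sigma]$ with $G(s)\le2\Lambda$. For it, \eqref{unif2} gives $Y_R(s)\le C\Lambda^3R^{-3}$. Thus $(\sigma,R)$ is admissible whenever $R\ge C_1/\sigma$, for a suitable $C_1$.

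Now let $(\sigma,R)$ be admissible, let $\vartheta\le\frac12$ with $\vartheta\sigma\ge\ell$, and put $R'=\vartheta^{-\delta}R$. By \eqref{adm} and Chebyshev's inequality there is an $s\in[t_1-2\vartheta\sigma,t_1-\vartheta\sigma]$ with
\[
G(s)\le6\Lambda,\qquad|\{\vr(s)>R\}|^{1/3}\le C\|v(s)\|_{L^6}^2\le C\vartheta^{-1}\Lambda^3\sigma^2 .
\]
Split $\Omega$ into $\{\vr(s)\le R\}$ and its complement. Since $a\delta=4$,
\[
Y_{R'}(s)\le C\vartheta^4Y_R(s)+CR^{-1}\|\vr(s)\|_{L^3}|\{\vr(s)>R\}|^{2/3}
\le C\vartheta^4(\Lambda\sigma)^3+C\vartheta^{-2}R^{-1}\Lambda^7\sigma^4 .
\]
Fix $\vartheta$ small and then $C_2$ large. The right-hand side is at most $(\Lambda\vartheta\sigma)^3$ if $R\ge C_2\Lambda^4\sigma$. In that case $(\vartheta\sigma,R')$ is admissible.

Start from $\sigma_0=\max\{\ell,t_*\Lambda^{-2}/2\}$ and $R_0=C_3\Lambda^2$. If $C_3$ is large, this pair is admissible, and $R_0\ge C_2\Lambda^4\sigma_0$ when $\sigma_0>\ell$. The last condition persists under the step above, because $R$ increases and $\sigma$ decreases. Iterating, we reach an admissible pair with $\ell\le\sigma<\ell/\vartheta$ and $R\le C\Lambda^2\ell^{-\delta}$. Since $(\vr-R)_+\le CR\,\beta(\vr/R)$, \eqref{adm} yields \eqref{excess1}.
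\end{proof}

\begin{lemma}\label{thin}
Let $I,\ell,\Lambda,R$ be as in Lemma \ref{excess}. Let $E$ be an ellipsoid with centre $x_0$, shortest semi-axis at most $\ell$ and longest semi-axis at most $L\le1$. Suppose that $B_{2L}(x_0)\subset\Omega$. Then
\[
\frac1\ell\int_I\int_E(\vr-2R)_+\dd x\dd t\le C\min\big\{\Lambda\ell L,\ \Lambda^3\ell^{5/2-\delta}\big\}.
\]
\end{lemma}

\begin{proof}
The set $E$ lies in a slab of thickness $2\ell$. Hence $\int_E|g|\le C\ell\|g\|_{W^{1,1}(\Omega)}$ for all $g\in W^{1,1}(\Omega)$.

First take $g=\chi\vr$, where $\chi$ is a cut-off between $B_L(x_0)$ and $B_{2L}(x_0)$. By \eqref{unif2}, $\int_{B_{2L}}\vr\le CL^2G$. With \eqref{CS} this gives $\|g\|_{W^{1,1}}\le CLG$. Averaging over $I$ gives the first bound.

Next take $g=(\vr-2R)_+$. By \eqref{CS} and \eqref{excess1},
\[
\|g\|_{W^{1,1}}\le C\Big(G\int_{\{\vr>2R\}}\vr\Big)^{1/2}\le C\big(GR\Lambda^3\ell^3\big)^{1/2}.
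\]
Averaging over $I$ gives the second bound.
\end{proof}

\section{$n$-independent bounds on the momentum}\label{sec:4}

Write $m=\rho u$. By \eqref{tau0}, the momentum equation reads
\begin{equation}\label{flux}
\partial_tm+\dv\Pi=\dv\Sigma+\rho f,
\end{equation}
where
\[
\Pi:=\rho u\otimes u+\big(1+p_n(\rho)+k\vr+\zz_n\vr^2\big)\Id,\qquad\Sigma:=S(u)+\tau_0 .
\]
The constant $1$ does not affect the equation. The properties that we shall use are
\begin{equation}\label{structure}
\Pi\ge\rho u\otimes u+c(1+\rho^\gamma)\Id,\qquad\operatorname*{ess\,sup}_t\int_\Omega\tr\Pi\dd x\le C,\qquad|\Sigma|^2\le C(1+\vr)\cG .
\end{equation}
Let $\langle g\rangle_r(x)$ be the mean of $g$ over $B_r(x)$. Let $G^*(t)$ be the supremum of $|J|^{-1}\int_JG$ over intervals $J\subset(0,T)$ containing $t$. Then $G^*\ge1$, and the Hardy--Littlewood inequality gives
\begin{equation}\label{HL}
|\{G^*>\Lambda\}|\le C/\Lambda .
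\end{equation}
Fix a radial mollifier $\eta\ge0$, supported in $B_1$ and positive on $\overline{B_{1/2}}$, and put $\eta_r=r^{-3}\eta(\cdot/r)$.

\subsection{A convex function adapted to a measure}

The next lemma supplies our test functions. It uses the fact that the Hessian of the logarithmic Laplace transform of a log-concave measure varies slowly in its own metric, as in \cite{BE}.

\begin{lemma}\label{convex}
There are absolute constants $c_1\in(0,\frac19]$ and $C$ with the following property. Let $\nu$ be a Borel probability measure on $\overline{B_1}$, and let $h\in(0,1)$. Then there are $\phi\in C^\infty(\R^3)$, with Hessian $\sH$, and finitely many ellipsoids
\[
F_j=z_j+\sqrt{c_1h}\,\sH(z_j)^{-1/2}\,\overline{B_1},\qquad z_j\in\overline{B_1},
\]
such that:
\begin{itemize}
\item[(a)] $|\nabla\phi(z)|\le1+|z|$ and $\Id\le\sH\le2h^{-1}\Id$;
\item[(b)] the $F_j$ cover $\overline{B_1}$, their concentric triples $F_j^*$ overlap at most $C$ times, and $\sH(z_j)\le2\sH$ on $F_j^*$;
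\item[(c)] $\nu(F_j)\,|F_j|\le Ch^3$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $g$ and $\phi_0$ from Lemma \ref{Sch}. For $z\in\R^3$ let $\mathbb P_z$ be the probability measure
\[
\mathbb P_z(\dd y)=|B_1|^{-1}\exp\big((z\cdot y-g(y)-\phi_0(z))/h\big)\dd y\qquad\text{on }B_1 .
\]
It is log-concave because $g$ is convex, and $\int\mathbb P_z\,\nu(\dd z)$ is the uniform distribution on $B_1$. Let $\bar y(z)$ and $\mathsf C(z)$ be its mean and covariance. Then $\nabla\phi_0=\bar y$ and $\nabla^2\phi_0=\mathsf C/h$. Hence $\phi=\phi_0+\frac12|z|^2$ satisfies (a).

Suppose that $v\cdot\sH(z)v\le9c_1h$. Under $\mathbb P_z$, the variable $Z=v\cdot(y-\bar y(z))/h$ has mean zero and variance at most $9c_1$. The density of $\mathbb P_{z+v}$ with respect to $\mathbb P_z$ is ${\rm e}^Z/\mathbb E\,{\rm e}^Z$. By Lemma \ref{Borell}, it is within $C\sqrt{c_1}$ of $1$ in $L^2(\mathbb P_z)$ when $c_1$ is small. The same lemma bounds the fourth central moment of each linear function of $y$ by a constant times its squared variance. By the Cauchy--Schwarz inequality we can therefore fix $c_1$ so that
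\begin{equation}\label{slow}
\tfrac12\sH(z)\le\sH(z+v)\le2\sH(z),\qquad|\mathbb P_{z+v}(Y)-\mathbb P_z(Y)|\le\tfrac14\quad\text{for all Borel sets }Y.
\end{equation}

Write $F(z,s)=z+s\sqrt{c_1h}\,\sH(z)^{-1/2}\overline{B_1}$. Choose a maximal family of points $z_j\in\overline{B_1}$ for which the sets $F(z_j,\frac14)$ are disjoint. It is finite by (a). For each $z\in\overline{B_1}$, the set $F(z,\frac14)$ meets some $F(z_j,\frac14)$. Then $\sH(z_j)\le4\sH(z)$ by \eqref{slow}, so $z\in F_j$. If $z\in F_j^*$, then $F(z_j,\frac14)\subset F(z,5)$, and these two sets have comparable volumes. This bounds the overlap and proves (b).

Finally, let $Y$ be the set where $(y-\bar y(z_j))\cdot\mathsf C(z_j)^{-1}(y-\bar y(z_j))\le12$. Markov's inequality gives $\mathbb P_{z_j}(Y)\ge\frac34$, so $\mathbb P_z(Y)\ge\frac12$ for $z\in F_j$. Therefore
\[
\tfrac12\nu(F_j)\le|Y|/|B_1|\le Ch^{3/2}\det\sH(z_j)^{1/2}\le Ch^3/|F_j| .\qedhere
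\]
\end{proof}

\subsection{Estimates on a single cell}

A \emph{cell} is a set
\[
Q=I\times E,\qquad I=[t_0-\ell,t_0+\ell],\qquad E=x_0+\sL\overline{B_1},
\]
where $\sL$ is a symmetric positive definite matrix with smallest eigenvalue $\ell$ and largest eigenvalue $L$. Thus the duration of a cell equals its thickness. Let $Q^*=I^*\times E^*$ be its concentric triple.

Fix a compact set $\cK\subset\Omega_T$. Choose $r_0\le\frac1{10}$ with $20r_0<\operatorname{dist}(\cK,\partial\Omega_T)$. Let $Q_0$ be a cell centred in $\cK$ with $\sL=r_0\Id$. We consider only cells with $Q^*\subset Q_0^*$.

Fix also $\delta\in(0,1)$, $r\in(0,r_0)$ and $\Lambda_0\ge1$. Constants may depend on $\cK$ and $\delta$, but not on $r$ or $\Lambda_0$. A tilde denotes convolution in $x$ with $\eta_{8r}$. We shall estimate the measure
\[
\dd\nu:=r^{1/2}\,\langle\rho\rangle_r^{\gamma+1/4}\,\langle\rho|u|^2\rangle_r^{1/4}\,\mathbf 1_{\{G^*(t)\le\Lambda_0\}}\dd x\dd t .
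\]
To each cell we attach the numbers
\begin{gather*}
\fa(Q)=\int_{Q^*}\tr(\sL^{-2}\wt\Pi),\qquad
\fb(Q)=L^{-2}\int_{Q^*}\tr\wt\Pi,\qquad
\fs(Q)=\ell^{-2}\int_{Q^*}\big(|\wt\Sigma|+\ell\wt\cG\big),\\
\Psi(Q)=|E|^{1/2}\fa(Q)^{3/2},\qquad\Theta(Q)=|E|^{1/2}\min\{\fb(Q),\fs(Q)\}^{3/2}.
\end{gather*}
The next three lemmas show that $\Psi$ controls $\nu$ on small cells, that this control passes to larger cells at the cost $\Theta$, and that $\Theta$ is controlled by energy and dissipation.

\begin{lemma}\label{small}
If $L\le r$, then $\nu(Q)\le C(r/L)\Psi(Q)$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off between $B_{2r}(x_0)$ and $B_{3r}(x_0)$, and put
\[
y(t)=r^{-3}\int\chi\rho,\qquad w(t)=1+\Big(r^{-3}\int_{B_{3r}(x_0)}\rho\Big)^\gamma,\qquad z(t)=r^{-3}\int_{B_{3r}(x_0)}\rho|u|^2 .
\]
For $x\in E$ we have $\langle\rho\rangle_r\le Cy$ and $\langle\rho|u|^2\rangle_r\le Cz$. By \eqref{structure} and Jensen's inequality, $\tr(\sL^{-2}\wt\Pi)\ge c(L^{-2}z+\ell^{-2}w)$ on $E$. With $a=\fa(Q)/|E|$, it follows that
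\[
\int_Iz\le Cr^2a,\qquad\int_Iw\le C\ell^2a .
\]
The continuity equation gives $|(y^{(\gamma+1)/2})'|\le Cr^{-1}\sqrt{wz}$. Since also $y^{(\gamma+1)/2}\le w$,
\[
\sup_Iy^{(\gamma+1)/2}\le C\ell^{-1}\int_Iw+Cr^{-1}\Big(\int_Iw\int_Iz\Big)^{1/2}\le C\ell a .
\]
H\"older's inequality now yields
\[
\nu(Q)\le C|E|\,r^{1/2}\sup_Iy^{(\gamma+1)/4}\Big(\int_Iw\Big)^{3/4}\Big(\int_Iz\Big)^{1/4}\le C|E|\,r\ell^2a^{3/2}.
\]
The claim follows because $|E|\ge cL\ell^2$ and $\Psi(Q)=|E|^2a^{3/2}$.
\end{proof}

\begin{lemma}\label{step}
Let $h\in(0,1)$ and $\nu(Q)>0$. Then $Q$ is covered by finitely many cells $Q'$, called its children, with the following properties. Their triples lie in $Q^*$ and overlap at most $C$ times, and
\[
\ell'\ge ch\ell,\qquad chL\le L'\le\sqrt h\,L .
\]
Moreover, if $N>0$ and $\mathcal R(Q')\ge0$ are numbers such that $\nu(Q')\le N(\Psi(Q')+\mathcal R(Q'))$ for every child, then
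\begin{equation}\label{step1}
\nu(Q)\le CN\Big(\Psi(Q)+h^{-3}\Theta(Q)+\sum_{Q'}\mathcal R(Q')\Big).
\end{equation}
The constants do not depend on $h$.
\end{lemma}

\begin{proof}
\emph{Case 1: $\fb(Q)<\fs(Q)$.} Let $\sL'=\frac1{10}\min\{\sL,hL\}$, the minimum being taken on eigenvalues. Cover $Q$ by cells with matrix $\sL'$ and centres in $Q$, whose triples have bounded overlap. These triples lie in $Q^*$. Since $\sL'^{-2}\le100(\sL^{-2}+(hL)^{-2}\Id)$, we have $\sum\fa(Q')\le C(\fa(Q)+h^{-2}\fb(Q))$. As $|E'|\le|E|$, it follows that
\[
\sum\Psi(Q')\le|E|^{1/2}\Big(\sum\fa(Q')\Big)^{3/2}\le C\big(\Psi(Q)+h^{-3}\Theta(Q)\big).
\]
This gives \eqref{step1}.

\emph{Case 2: $\fs(Q)\le\fb(Q)$.} Put $z=\sL^{-1}(x-x_0)$. Apply Lemma \ref{convex} to the normalized $z$-marginal of $\nu|_Q$. The set $E'=x_0+\sL F_j$ is an ellipsoid whose matrix is given by
\[
\sL'^{-2}=(c_1h)^{-1}\sL^{-1}\sH(z_j)\sL^{-1}.
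\]
By part (a) of that lemma, $\frac12c_1h^2\sL^2\le\sL'^2\le c_1h\sL^2$. This gives the stated bounds on $\ell'$ and $L'$, and also $\ell'\le\ell/3$. For each $j$, cover $I$ by intervals $I'$ of length $2\ell'$, centred in $I$, whose triples have bounded overlap. The children are the sets $I'\times E'$. Their triples have bounded overlap and lie in the concentric double $2Q$. By part (c),
\begin{equation}\label{massbd}
\nu(Q\cap Q')\,|E'|\le Ch^3\nu(Q)|E| .
\end{equation}

Test the mollified form of \eqref{flux} with
\[
\varphi(x,t)=\chi(t)\,\zeta(z)\,\sL^{-1}(\nabla\phi)(z).
\]
Here $\chi$ is a cut-off between $2I$ and $I^*$, and $\zeta$ is a cut-off between $B_2$ and $B_3$. We have
\[
\nabla\varphi=\chi\,\sL^{-1}(\zeta\sH+\nabla\phi\otimes\nabla\zeta)\sL^{-1},\qquad|\nabla\varphi|\le Ch^{-1}\ell^{-2},\qquad|\varphi|\le C\ell^{-1}.
\]
Since $\wt\Pi\ge0$, the part of $\wt\Pi:\nabla\varphi$ containing $\nabla\zeta$ is bounded by $C\tr(\sL^{-2}\wt\Pi)$. By \eqref{structure},
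\[
\ell^{-1}|\sL^{-1}m|\le\rho|\sL^{-1}u|^2+\ell^{-2}\rho\le C\tr(\sL^{-2}\Pi).
\]
Thus $|\wt m\cdot\partial_t\varphi|\le C\tr(\sL^{-2}\wt\Pi)$ as well. The terms with $\Sigma$ and $\rho f$ contribute at most $Ch^{-1}\fs(Q)$. Using part (b) of Lemma \ref{convex}, we obtain
\begin{equation}\label{virial}
h\sum_{Q'}\fa(Q')\le C\int_{2Q}\tr\big(\sL^{-1}\sH\,\sL^{-1}\wt\Pi\big)\le C\big(\fa(Q)+h^{-1}\fs(Q)\big).
\end{equation}

For each child, $\nu(Q\cap Q')$ is at most $2N\mathcal R(Q')$ or at most $2N|E'|^{1/2}\fa(Q')^{3/2}$. In the second event, multiply by $\nu(Q\cap Q')^{1/2}$ and use \eqref{massbd} to get
\[
\nu(Q\cap Q')\le CN^{2/3}\big(\nu(Q)|E|\big)^{1/3}\,h\,\fa(Q').
\]
Sum over the children and apply \eqref{virial}:
\[
\nu(Q)\le2N\sum\mathcal R(Q')+CN^{2/3}\big(\nu(Q)|E|\big)^{1/3}\big(\fa(Q)+h^{-1}\fs(Q)\big).
\]
Young's inequality gives \eqref{step1}, because $|E|^{1/2}\fs(Q)^{3/2}=\Theta(Q)$ in this case.
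\end{proof}

\begin{lemma}\label{cost}
Let $\Lambda$ be the supremum of $|J|^{-1}\int_JG$ over intervals $J$ with $I^*\subset J\subset(0,T)$. Then
\[
\Theta(Q)\le C\ell^{-\delta}\Lambda^{1/3}\int_{Q^*}\big(\wt\cG+\Lambda\tr\wt\Pi\big).
\]
\end{lemma}

\begin{proof}
Put
\[
e=\ell^{-1}\int_{Q^*}\tr\wt\Pi,\qquad g=\ell^{-1}\int_{Q^*}\wt\cG,\qquad\sigma=\ell\min\{\fb(Q),\fs(Q)\}.
\]
We may assume $\sigma>0$. By \eqref{structure}, $e\le C$. From $\sigma\le\ell\,\fb(Q)=e\ell^2/L^2$ we obtain
\begin{equation}\label{shape}
L\le\ell\sqrt{e/\sigma},\qquad|E|\le C\ell^3e/\sigma,\qquad\Theta(Q)\le Ce^{1/2}\sigma .
\end{equation}
It therefore suffices to prove
\begin{equation}\label{goal}
e^{1/2}\sigma\le C\ell^{1-\delta}\Lambda^{1/3}(g+\Lambda e).
\end{equation}

Apply Lemma \ref{excess} to $I^*$ with $t_*=12r_0$, and Lemma \ref{thin} to the translates of $E^*$ by vectors of length at most $8r$. Averaging over the translates gives $\ell^{-1}\int_{Q^*}(1+\wt\vr)\le C(R|E|+\mu)$, where
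\[
R\le C\Lambda^2\ell^{-\delta},\qquad\mu:=\min\{\Lambda\ell L,\ \Lambda^3\ell^{5/2-\delta}\}.
\]
By $\sigma\le\ell\,\fs(Q)$, \eqref{structure} and the Cauchy--Schwarz inequality,
\[
\sigma\le\ell g+C\sqrt{gR|E|}+C\sqrt{g\mu}.
\]
We distinguish three cases according to the largest term on the right.

If it is the first, \eqref{goal} follows from $e\le C$.

If it is the second, \eqref{shape} gives $\sigma^3\le CgR\ell^3e$. Hence $e^{1/2}\sigma\le C\ell^{1-\delta}g^{1/3}(\Lambda e)^{2/3}$.

If it is the third, the two bounds in $\mu$ and \eqref{shape} give
\[
\sigma^{5/2}\le C\Lambda\ell^2e^{1/2}g,\qquad\sigma^2\le C\Lambda^3\ell^{5/2-\delta}g .
\]
Their product yields $\sigma\le C\ell^{1-\delta}\Lambda^{8/9}e^{1/9}g^{4/9}$. Since $e\le C$, it follows that
\[
e^{1/2}\sigma\le C\ell^{1-\delta}\Lambda^{1/3}(\Lambda e)^{5/9}g^{4/9}.
\]
In the last two cases, Young's inequality gives \eqref{goal}.
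\end{proof}

\subsection{Induction on scales}

\begin{proposition}\label{key}
For all $r\in(0,r_0)$ and $\Lambda_0\ge1$,
\begin{equation}\label{key1}
\int_{\cK\cap\{G^*\le\Lambda_0\}}\langle\rho\rangle_r^{\gamma+1/4}\langle\rho|u|^2\rangle_r^{1/4}\dd x\dd t\le C\Lambda_0^{1/3}\,r^{-1/2-8\delta}.
\end{equation}
\end{proposition}

\begin{proof}
Finitely many cells $Q_0$ cover $\cK$, so it is enough to bound $\nu(Q_0)$. Put $h=r^\delta$. Starting from $Q_0$, replace each cell with $L>r$ and $\nu(Q)>0$ by its children. Each generation reduces $L$ by a factor of at least $\sqrt h$, so the process stops after at most $2/\delta+1$ generations. Every cell produced has $\ell\ge cr^3$ and $L\ge chr$.

For these cells define
\[
\mathcal R(Q)=r^{-6\delta}\Lambda_0^{1/3}\int_{Q^*}\big(\wt\cG+\min\{G^*,r^{-3}\}\tr\wt\Pi\big).
\]
Bounded overlap gives $\sum_{Q'}\mathcal R(Q')\le C\mathcal R(Q)$. The number $\Lambda$ in Lemma \ref{cost} satisfies $\Lambda\le C/\ell\le Cr^{-3}$, and $\Lambda\le G^*$ on $I^*$. In particular $\Lambda\le\Lambda_0$ if $\nu(Q)>0$. For such cells, therefore,
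\[
h^{-3}\Theta(Q)\le C\mathcal R(Q).
\]

By Lemma \ref{small}, the inequality $\nu(Q)\le N(\Psi(Q)+\mathcal R(Q))$ holds with $N=Ch^{-1}$ for every cell that has no children. By Lemma \ref{step}, it passes from the children to their parent with $N$ replaced by $CN$. The number of generations is bounded in terms of $\delta$, so
\[
\nu(Q_0)\le Ch^{-1}\big(\Psi(Q_0)+\mathcal R(Q_0)\big).
\]
Finally $\Psi(Q_0)\le C$. By \eqref{unif} and \eqref{HL}, $\mathcal R(Q_0)\le Cr^{-6\delta}\Lambda_0^{1/3}\log(1/r)$. This proves \eqref{key1}.
\end{proof}

\begin{corollary}\label{mombd}
Let $0<2\alpha<\frac{8\gamma-9}{4\gamma+1}$, and put
\[
\omega_r(x,t):=\int_{B_r(x)}\frac{|\nabla u(y,t)|}{|x-y|^2}\dd y .
\]
For every compact $\cK\subset\Omega_T$ and all sufficiently small $r$,
\begin{equation}\label{mombd1}
\big\|\langle|m|\rangle_r\big\|_{L^2(\cK)}\le Cr^{\alpha-1},\qquad\int_\cK|m|\,\omega_r\dd x\dd t\le Cr^\alpha .
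\end{equation}
\end{corollary}

\begin{proof}
Let $\bar\gamma=\gamma+\frac14$ and $e_r=\langle\rho|u|^2\rangle_r$. Let $X(t)$ be the integral of $\langle\rho\rangle_r^{\bar\gamma}e_r^{1/4}$ over the time slice $\cK_t$. We have
\[
\langle|m|\rangle_r^2\le\langle\rho\rangle_re_r,\qquad e_r\le Cr^{-3},\qquad\int_{\cK_t}e_r\le C .
\]
By H\"older's inequality,
\[
\int_{\cK_t}\langle|m|\rangle_r^2\le X^{1/\bar\gamma}\Big(\int_{\cK_t}e_r^{\frac{4\gamma}{4\gamma-3}}\Big)^{1-1/\bar\gamma}\le CX^{1/\bar\gamma}\,r^{-9/(4\bar\gamma)} .
\]
Split $(0,T)$ into the sets $\{2^j\le G^*<2^{j+1}\}$, $j\ge0$. By \eqref{key1} and \eqref{HL},
\[
\int_0^TX^{1/\bar\gamma}\dd t\le C\sum_{j\ge0}\big(2^{j/3}r^{-1/2-8\delta}\big)^{1/\bar\gamma}\,2^{-j(1-1/\bar\gamma)} .
\]
The series converges because $\bar\gamma-1>\frac13$. Hence
\[
\|\langle|m|\rangle_r\|_{L^2(\cK)}^2\le Cr^{-(11+32\delta)/(4\gamma+1)}.
\]
Since $2-\frac{11}{4\gamma+1}=\frac{8\gamma-9}{4\gamma+1}$, a small choice of $\delta$ gives the first bound.

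Next, $\omega_r\le C\sum_{j\ge0}r_j\langle|\nabla u|\rangle_{r_j}$ with $r_j=2^{-j}r$. By Fubini's theorem, with $\cK'$ a slightly larger compact set,
\[
\int_\cK|m|\omega_r\le C\sum_jr_j\|\langle|m|\rangle_{r_j}\|_{L^2(\cK')}\|\nabla u\|_{L^2(\Omega_T)}\le Cr^\alpha .\qedhere
\]
\end{proof}

\begin{remark}
For the lump described in Section \ref{sec:1}, present throughout a time interval of fixed length, $\nu$ has mass of order $r^{9/4-2\gamma}$. This explains the threshold $\frac98$.
\end{remark}

\section{Passing to the limit in the Fokker--Planck equation}\label{sec:5}

We restore the index $n$ and pass to subsequences without comment. By \eqref{unif} we may assume that $u_n\rightharpoonup u$ in $L^2(0,T;H^1_0(\Omega))$. Let $\tau_n$ denote the extra stress in $({\rm P}_n)$.

\begin{lemma}\label{psiconv}
There is a $\psi\ge0$ such that
\begin{gather*}
\psi_n\to\psi\ \text{ in }L^1(\Omega_T\times D),\qquad
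\hpsi_n^{1/2}\rightharpoonup\hpsi^{1/2}\ \text{ in }L^2(0,T;H^1_M),\\
\tau_n\to\tau(\psi)\ \text{ in }L^s(\Omega_T)\quad\text{for all }s<\tfrac54 .
\end{gather*}
Moreover, $\vr=\int_D\psi\dd q$ is a weak solution of \eqref{number} with initial value $\vr_0$.
\end{lemma}

\begin{proof}
Fix $H\in C_c^\infty[0,\infty)$ and a smooth domain $D'\Subset D$. By \eqref{CS}, $H(\vr_n)\psi_n$ is bounded in $L^1(0,T;W^{1,1}(\Omega\times D'))$. By Lemma \ref{renapprox} and \eqref{CS}, its time derivative is bounded in $L^1(0,T;H^{-j}(\Omega\times D'))$ for large $j$. The Aubin--Lions--Simon lemma \cite[Corollary 4]{Simon} makes it relatively compact in $L^1(\Omega_T\times D')$.

If $0\le H\le1$ and $H=1$ on $[0,N]$, then $\|(1-H(\vr_n))\psi_n\|_{L^1}\le CN^{-2/3}$ by \eqref{unif2}. The entropy bound makes $\psi_n$ equi-integrable. Hence $\psi_n\to\psi$ in $L^1(\Omega_T\times D)$. The second convergence then follows from \eqref{unif}.

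In the formula \eqref{tau0} for $\tau_0$, insert $1=\chi(q)+(1-\chi(q))$ with $\chi\in C_c^\infty(D)$ and $0\le\chi\le1$. The part with $\chi$ converges in $L^1(\Omega_T)$, after an integration by parts in $q$. The other part has $L^1$ norm at most $C\|(1-\chi)\psi_n\|_{L^1}^{1/2}$, which is uniformly small when $\chi$ is close to $1$. So $\tau_0(\psi_n)\to\tau_0(\psi)$ in $L^1$.

The sequence $\sqrt{\zz_n}\vr_n$ is bounded in $L^{10/3}$ and converges in $L^1$ to $\sqrt\zz\vr$. Hence $\zz_n\vr_n^2\to\zz\vr^2$ in $L^1$. The convergence of $\tau_n$ now follows from \eqref{unif2}.

Finally, $\vr_n$ is bounded in $L^2(0,T;L^{3/2})$ and converges in $L^2(0,T;L^1)$. It therefore converges in $L^2(0,T;L^{6/5})$, and we may pass to the limit in \eqref{number}.
\end{proof}

\begin{lemma}\label{grad}
Let $B'\in C_c^\infty[0,\infty)$ and $T'<T$. Then $\nabla B(\vr_n)\to\nabla B(\vr)$ strongly in $L^2(\Omega\times(0,T'))$.
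\end{lemma}

\begin{proof}
Weak convergence is clear from \eqref{CS}. Let $\beta$ be the convex function with $\beta''=(B')^2$ that vanishes for large arguments. For $\chi\in C_c^\infty(0,T)$, equation \eqref{renvr} gives
\begin{equation}\label{betaid}
\int_{\Omega_T}\Big[-\chi'\beta(\vr_n)+\chi\big(\vr_n\beta'(\vr_n)-\beta(\vr_n)\big)\dv u_n+\varepsilon\chi|\nabla B(\vr_n)|^2\Big]=0 .
\end{equation}
We first show that $(\vr,u)$ satisfies the same identity.

Take $N$ so large that $\beta=0$ on $[N,\infty)$. Choose a smooth nondecreasing $V$, constant for large $s$, with $V(s)=s$ on $[0,N]$ and $|sV''(s)|\le C/\log N$. By \eqref{CS},
\[
\int_{\Omega_T}|V''(\vr_n)||\nabla\vr_n|^2\le C/\log N .
\]
Let $n\to\infty$ in \eqref{renvr} for $V$, and put $v=V(\vr)$. For every bounded $w\in H^1(\Omega_T)$ that vanishes near $t=0$ and $t=T$, we obtain
\[
\Big|\int_{\Omega_T}\big[-v\,\partial_tw-vu\cdot\nabla w+\varepsilon\nabla v\cdot\nabla w+(\vr V'(\vr)-v)\,w\dv u\big]\Big|\le\frac{C\|w\|_{L^\infty}}{\log N}.
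\]
Take $w=(\chi\beta'(v^\sigma))^\sigma$, where the superscript denotes mollification in time with an even kernel, and let $\sigma\to0$. The last term on the left disappears, because $(\vr V'(\vr)-v)\beta'(v)=0$. Since $\beta(v)=\beta(\vr)$ and $\beta'(v)=\beta'(\vr)$, the other terms become the left-hand side of \eqref{betaid} for $(\vr,u)$. This does not depend on $N$, so it is zero.

The first two terms of \eqref{betaid} converge as $n\to\infty$, and hence so does the third. This gives strong convergence on compact subintervals of $(0,T)$.

It remains to control small times. By \eqref{renvr}, for a.e.\ $t$,
\[
\limsup_n\ \varepsilon\int_0^t\|\nabla B(\vr_n)\|_{L^2}^2\le\int_\Omega\beta(\vr_0)-\int_\Omega\beta(\vr(t))+C\sqrt t .
\]
By \eqref{number} and the entropy bound, $\vr(t)\rightharpoonup\vr_0$ in $L^1$ as $t\to0$. Since $\beta$ is convex, the upper limit of the right-hand side as $t\to0$ is at most zero.
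\end{proof}

\begin{corollary}\label{FPlimit}
The pair $(u,\psi)$ satisfies \eqref{renFP}.
\end{corollary}

\begin{proof}
Let $\zeta$ be any of $H$, $H'$, $H''$, and choose $B$ with $B'=1$ on $\operatorname{supp}H$. As a function of $(x,t)$ with values in $L^2(D)$, the sequence $\zeta(\vr_n)\sqrt{\psi_n}$ is uniformly bounded and converges almost everywhere. This handles the terms that are linear in $u_n$, $\nabla u_n$, $\nabla\sqrt{\psi_n}$ or $M^{1/2}\nabla_q\hpsi_n^{1/2}$, all of which converge weakly in $L^2$.

By Lemma \ref{grad}, the sequence
\[
\zeta(\vr_n)\sqrt{\psi_n}\,\nabla\vr_n=\zeta(\vr_n)\sqrt{\psi_n}\,\nabla B(\vr_n)
\]
converges strongly in $L^2(\Omega\times D\times(0,T'))$. Since $\nabla\psi_n=2\sqrt{\psi_n}\,\nabla\sqrt{\psi_n}$, this handles the terms containing $\nabla\vr_n$.
\end{proof}

\section{Existence of a solution to $({\rm P})$}\label{sec:6}

Fix $\alpha$ as in Corollary \ref{mombd}, and note that $\alpha<1$. By \eqref{unif} and the equations, we may assume that
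\[
\rho_n\to\rho\ \text{ in }C_w([0,T];L^\gamma(\Omega)),\qquad m_n\to m\ \text{ in }C_w([0,T];L^{\frac{2\gamma}{\gamma+1}}(\Omega)).
\]
An overline denotes a weak limit. Let $T_j(s)=jT_1(s/j)$, where $T_1$ is smooth and concave, $T_1(s)=s$ for $s\le1$, and $T_1(s)=2$ for $s\ge3$. By \eqref{renmass}, $T_j(\rho_n)\to\overline{T_j(\rho)}$ in $C_w([0,T];L^2(\Omega))$.

\begin{lemma}\label{convect}
We have $m=\rho u$, and $\rho_nu_n\otimes u_n\to\rho u\otimes u$ in the sense of distributions on $\Omega_T$.
\end{lemma}

\begin{proof}
The sequence $T_j(\rho_n)$ converges strongly in $L^2(0,T;H^{-1})$, so $T_j(\rho_n)u_n\rightharpoonup\overline{T_j(\rho)}\,u$. By \eqref{unif},
\[
\|(\rho_n-T_j(\rho_n))u_n\|_{L^1}\le Cj^{(1-\gamma)/2}.
\]
Since $\overline{T_j(\rho)}\uparrow\rho$, it follows that $m=\rho u$.

For fixed $r$, $m_n\otimes(\eta_r*u_n)\to m\otimes(\eta_r*u)$ in distributions, because $m_n$ converges in $C_w$. The standard potential estimate gives
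\begin{equation}\label{potential}
r^{-3}\int_{B_r(x)}|u_n(x)-u_n(y)|\dd y\le C\omega_{r,n}(x),
\end{equation}
where $\omega_{r,n}$ is the function $\omega_r$ associated with $u_n$. By \eqref{mombd1}, replacing $\eta_r*u_n$ by $u_n$ changes the product by at most $Cr^\alpha$ in $L^1(\cK)$. The first bound in \eqref{mombd1} passes to the limit, and it implies the second. So the same error bound holds for $(m,u)$. Now let $r\to0$.
\end{proof}

Put $\mu^\star=\frac23\mu^S+\mu^B$ and $\mathsf R=\nabla^2\Delta^{-1}$.

\begin{lemma}\label{evf}
Let $\zeta\in C_c^\infty(\Omega_T)$. Let $b\in C^1[0,\infty)$ be constant for large $s$, with $b(0)=0$, and put $b_n=b(\rho_n)$. For all sufficiently small $\ell$,
\begin{equation}\label{evf1}
\Big|\int_{\Omega_T}\zeta\Big[\big(p_n(\rho_n)-\mu^\star\dv u_n\big)(b_n-\eta_\ell*b_n)-\tau_n:\mathsf R(b_n-\eta_\ell*b_n)\Big]\Big|\le C\ell^\alpha\|b\|_*,
\end{equation}
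where $\|b\|_*=\sup_s(|b(s)|+|sb'(s)|)$ and $C$ does not depend on $n$, $\ell$ or $b$.
\end{lemma}

\begin{proof}
We may assume that $\|b\|_*=1$. By Newton's theorem, the smooth kernel
\[
\mathsf k_r=\nabla\Delta^{-1}(\eta_{r/2}-\eta_r)=r^{-2}\mathsf k_1(\cdot/r)
\]
is supported in $\overline{B_r}$. Put $W=\mathsf k_r*b_n$, so that $|W|\le Cr$. By \eqref{renmass},
\[
(\partial_t+u_n\cdot\nabla)W=\int\big((u_n(x)-u_n(y))\cdot\nabla\big)\mathsf k_r(x-y)\,b_n(y)\dd y-\mathsf k_r*\big[(\rho_nb'(\rho_n)-b_n)\dv u_n\big].
\]
By \eqref{potential}, this is bounded pointwise by $C\omega_{r,n}$.

The field $W$ is smooth in $x$ and has one square-integrable time derivative. We may therefore test the momentum equation with $\zeta W$. The terms in which $W$ is not differentiated are $O(r)$ by \eqref{unif} and \eqref{unif2}. The term $\zeta m_n\cdot(\partial_t+u_n\cdot\nabla)W$ contributes $O(r^\alpha)$ by \eqref{mombd1}. Since $W$ is a gradient, integration by parts gives
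\[
\int\zeta\,S(u_n):\nabla W=\mu^\star\int\zeta\dv u_n\dv W+O(r).
\]
Hence
\[
\Big|\int_{\Omega_T}\zeta\big[(p_n(\rho_n)-\mu^\star\dv u_n)\dv W-\tau_n:\nabla W\big]\Big|\le Cr^\alpha .
\]
Sum over $r=2^{-i}\ell$, $i\ge0$. The sums telescope. As $r\to0$, $\eta_r*b_n\to b_n$ boundedly almost everywhere, and $\mathsf R(\eta_r*b_n)\to\mathsf Rb_n$ in $L^5$. This proves \eqref{evf1}.
\end{proof}

\begin{lemma}\label{strong}
We have $\rho_n\to\rho$ in $L^1(\Omega_T)$ and $p_n(\rho_n)\to c_p\rho^\gamma$ in $L^1_{\rm loc}(\Omega_T)$. The pair $(\rho,u)$ satisfies \eqref{renmass}.
\end{lemma}

\begin{proof}
\emph{Concentrations.} In \eqref{evf1} take $\zeta\ge0$ and $0\le b\le1$, with $b=0$ on $[0,N]$, $b=1$ on $[2N,\infty)$ and $\|b\|_*\le C$. Then $\sup_t\|b_n\|_{L^1(\Omega)}\le C/N$. By \eqref{unif}, \eqref{unif2} and the boundedness of $\mathsf R$ on $L^5$,
\[
\int_{\{\rho_n>2N\}}\zeta\,p_n(\rho_n)\le C\big(\ell^\alpha+\ell^{-3}N^{-1}+N^{-1/5}\big).
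\]
Choosing $\ell$ small and then $N$ large makes the right-hand side as small as we wish. Hence $\rho_n^\gamma$ is locally equi-integrable, and $\kappa_n(\rho_n^4+\rho_n^\Gamma)\to0$ in $L^1_{\rm loc}$.

\emph{The effective viscous flux.} Take $b=T_j$ in \eqref{evf1} and let $n\to\infty$. Here $\eta_\ell*b_n$ converges uniformly on $\operatorname{supp}\zeta$. Also $\tau_n$ converges strongly in $L^{6/5}$, while $\mathsf R(b_n-\eta_\ell*b_n)$ converges weakly in $L^6$. Then let $\ell\to0$. The stress term disappears, and we obtain
\begin{equation}\label{evf2}
c_p\Big(\overline{\rho^\gamma T_j(\rho)}-\overline{\rho^\gamma}\;\overline{T_j(\rho)}\Big)=\mu^\star\Big(\overline{T_j(\rho)\dv u}-\overline{T_j(\rho)}\dv u\Big)\qquad\text{a.e.\ in }\Omega_T .
\end{equation}

\emph{Oscillations.} The rest is the argument of \cite{FNP}. We have
\[
(s^\gamma-s'^\gamma)(T_j(s)-T_j(s'))\ge|T_j(s)-T_j(s')|^{\gamma+1}.
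\]
Convexity and concavity give $\overline{\rho^\gamma}\ge\rho^\gamma$ and $\overline{T_j(\rho)}\le T_j(\rho)$. Hence the left-hand side of \eqref{evf2} is at least $c_p$ times the weak limit of $|T_j(\rho_n)-T_j(\rho)|^{\gamma+1}$. Integrating over $\Omega_T$,
\[
\limsup_n\|T_j(\rho_n)-T_j(\rho)\|_{L^{\gamma+1}}^{\gamma+1}\le C\limsup_n\|T_j(\rho_n)-T_j(\rho)\|_{L^2}.
\]
Since $\gamma+1>2$, both sides are bounded independently of $j$. Extend $(\rho_n,u_n)$ to negative times by $(\rho_{0,n},0)$, and apply Lemma \ref{Fei}. This gives \eqref{renmass} for $(\rho,u)$, including the initial condition. The case $b(s)=s$ follows from Lemma \ref{convect}.

Let $L_j(s)=s\int_1^sT_j(z)z^{-2}\dd z$, so that $sL_j'-L_j=T_j$. This function is affine for large $s$, and is admissible in \eqref{renmass} by approximation at $s=0$. Subtract the equations for $\rho_n$ and $\rho$, and let $n\to\infty$. The right-hand side of \eqref{evf2} is nonnegative, so for a.e.\ $t$
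\[
\int_\Omega\Big(\overline{L_j(\rho)}-L_j(\rho)\Big)(t)\dd x\le\int_0^t\int_\Omega\Big(T_j(\rho)-\overline{T_j(\rho)}\Big)\dv u .
\]
As $j\to\infty$, $T_j(\rho)-\overline{T_j(\rho)}$ tends to zero in $L^1$ and is bounded in $L^{\gamma+1}$. So the right-hand side tends to zero, and $\overline{\rho\log\rho}=\rho\log\rho$. Strict convexity gives $\rho_n\to\rho$ in $L^1(\Omega_T)$ \cite[Lemma 3.34]{NS}. The convergence of the pressure follows from the first part of the proof.
\end{proof}

\begin{theorem}\label{main}
Assume \eqref{springs} and \eqref{data}; in particular, let $\gamma>\frac98$ and $\zz\ge0$. Then problem {\rm(P)} has a bounded-energy renormalized solution $(\rho,u,\psi)$ on $(0,T)$. If $\zz>0$, or more generally if $\vr|\nabla u|\in L^1(\Omega_T)$, then $\psi$ also satisfies the Fokker--Planck equation \eqref{FP} in the usual weak sense.
\end{theorem}

\begin{proof}
We verify Definition \ref{def} for the limit constructed above. Part (ii) is contained in Lemma \ref{strong}, and part (iv) is Corollary \ref{FPlimit}. Equation \eqref{number} was obtained in Lemma \ref{psiconv}.

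Lemmas \ref{psiconv}, \ref{convect} and \ref{strong} give \eqref{mom} for test functions in $C_c^\infty(\Omega_T)$. Since $m_n\to\rho u$ in $C_w([0,T];L^{2\gamma/(\gamma+1)})$, we have $(\rho u)(0)=\rho_0u_0$. The identity therefore extends to test functions in $C_c^\infty(\Omega\times[0,T))$. This proves (iii).

For (i), discard the artificial pressure in the energy inequality for $({\rm P}_n)$, and use $\zz_n\ge\zz$ on its left-hand side. Multiply by a nonnegative function of time and integrate. Each term on the left is lower semicontinuous under the convergences above. For the kinetic energy this follows from the convexity of $|m|^2/\rho$. The right-hand sides converge, so \eqref{energy} holds.

The last assertion is Lemma \ref{consistent}.
\end{proof}

\begin{remark}
If $\psi_0=0$, then \eqref{number} gives $\psi=0$. Theorem \ref{main} then yields bounded-energy weak solutions to the isentropic Navier--Stokes equations in $\Omega$, with the no-slip condition, for all $\gamma>\frac98$.
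\end{remark}

\section{Conclusions}

We have shown that the three-dimensional compressible bead-spring chain model has global solutions for $\gamma>\frac98$ and all finite-energy data, with or without the quadratic interaction term. That term makes the drag in the Fokker--Planck equation integrable. It is not needed for compactness of the stress or of the solvent density.

Two questions remain. The first is whether, for $\zz=0$, the Fokker--Planck equation holds without renormalization. By Lemma \ref{consistent} it would suffice to prove $\vr|\nabla u|\in L^1(\Omega_T)$, which we have not been able to do. The second is the range $1<\gamma\le\frac98$, which to our knowledge is open even without polymers. Our proof uses $\gamma>\frac98$ only to obtain \eqref{mombd1}. Any proof of that bound for a smaller $\gamma>1$, with some $\alpha>0$, would extend Theorem \ref{main} to that exponent.

\appendix

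\section{Results quoted from the literature}

\begin{lemma}[Schr\"odinger system; see \cite{DG}]\label{Sch}
Let $\nu$ be a Borel probability measure on $\overline{B_1}$, and let $h>0$. There are functions $g$ and $\phi_0$, bounded on $\overline{B_1}$, such that for all $y,z\in\R^3$
\[
{\rm e}^{\phi_0(z)/h}=\frac1{|B_1|}\int_{B_1}{\rm e}^{(z\cdot y'-g(y'))/h}\dd y',\qquad
{\rm e}^{g(y)/h}=\int{\rm e}^{(z'\cdot y-\phi_0(z'))/h}\,\nu(\dd z').
\]
These formulae show that both functions are smooth and convex.
\end{lemma}

\begin{lemma}[Borell's lemma; see {\cite[Section 2.4]{BGVV}}]\label{Borell}
There is an absolute constant $c>0$ with the following property. If $Y$ is a random vector with a log-concave density, and $Z$ is an affine function of $Y$ with mean zero and variance one, then $\mathbb E\,{\rm e}^{c|Z|}\le2$.
\end{lemma}

\begin{lemma}[Feireisl; see {\cite[Lemma 3.8]{FN}}]\label{Fei}
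Let $\mathcal O$ be a bounded space-time cylinder. Suppose that $0\le\rho_n\rightharpoonup\rho$ in $L^1(\mathcal O)$, that $u_n\rightharpoonup u$ and $\nabla u_n\rightharpoonup\nabla u$ in $L^2(\mathcal O)$, and that each $(\rho_n,u_n)$ is a renormalized solution of the continuity equation in $\mathcal O$. If
\[
\sup_j\limsup_n\|T_j(\rho_n)-T_j(\rho)\|_{L^s(\mathcal O)}<\infty\qquad\text{for some }s>2,
\]
then $(\rho,u)$ is a renormalized solution in $\mathcal O$.
\end{lemma}

\end{document}
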